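\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\h}{\hbar}
\newcommand{\p}{\partial}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{Cohomological field theories and Hirota equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A.~Givental proved that the total descendent potential of the
$A_{n-1}$-singularity satisfies the Hirota equations of the $n$KdV hierarchy.
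We prove that the potential of every cohomological field theory with unit,
semisimple or not, satisfies a canonical system of Hirota bilinear equations
with constant coefficients, and we describe all such equations. The system is
equivalent to the Dubrovin--Zhang hierarchy. In particular we obtain Hirota
equations for all isolated hypersurface singularities (for $A_{n-1}$ they give
the $n$KdV hierarchy), and for the Gromov--Witten potentials of all smooth
projective varieties. The proof uses the tautological relations on moduli
spaces of curves which come from the $A_3$-singularity.
\end{abstract}

\maketitle

\section{Introduction: Singularities and cohomological field theories.}

Let $H$ be an $N$-dimensional vector space with a non-degenerate symmetric
form $(\cdot,\cdot)$ and a vector $\one$.\footnote{The ground field is $\CC$
or any extension of it. The space $H$ may be $\ZZ_2$-graded, with all
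structures preserving parity. Polynomials are then understood in the
supercommutative sense, and the proofs are unchanged apart from the sign rule.}
A {\em cohomological field theory with unit} \cite{KM}, or CohFT, is a
collection of $S_n$-equivariant maps
$\Omega_{g,n}:H^{\otimes n}\to H^*(\M_{g,n})$, $2g-2+n>0$, with two properties.
The pull-back of $\Omega_{g,n}$ by each gluing map is the contraction of the
classes $\Omega$ on the factors. Insertion of $\one$ is the pull-back by the
forgetful map, and $\Omega_{0,3}(a,b,\one)=(a,b)$. The degree-$0$ part of a
CohFT is again a CohFT, called {\em topological}; such theories are the same
thing as Frobenius algebras.

The {\em potential} of a CohFT is the following function of
$\bt=t_0+t_1z+\dots\in H[z]$:
\begin{equation}\label{pot}
\A=\exp\sum_{2g-2+n>0}\frac{\h^{g-1}}{n!}\lan \bt,\dots,\bt\ran_{g,n},\quad
\lan \bt,\dots,\bt\ran_{g,n}=
\int_{\M_{g,n}}\Omega_{g,n}(\bt(\psi_1),\dots,\bt(\psi_n)).
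\end{equation}
For $H=\CC$ and $\Omega_{g,n}=1$ it is a tau-function of the KdV hierarchy
\cite{W,Ko}. Givental \cite{GiQ} attached a total descendent potential to each
isolated singularity. In \cite{Gi} he proved that for $A_{n-1}$ it satisfies
the Hirota equations of the $n$KdV hierarchy, by constructing solutions of
these equations from $n-1$ solutions of KdV.

His theorem was extended to simple singularities by Givental--Milanov and
Frenkel--Givental--Milanov \cite{GM,FGM}, and to Fano orbifold lines by
Milanov--Shen--Tseng \cite{MST}. Recently Milanov \cite{M2} treated simple
elliptic singularities, and Carlet, van de Leur and Shadrin \cite{CLS} treated
Hurwitz spaces of rational functions. In these works the equations are sums of
vertex operators over orbits of a monodromy group. The method needs a
semisimple Frobenius structure and good control of the monodromy. On the other
hand, every CohFT has a hierarchy of evolutionary equations. It was introduced
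by Dubrovin and Zhang \cite{DZ}, and its polynomiality was proved in \cite{BPS}
for semisimple theories and in \cite{BLS,BSS} in general.

We will show that Hirota equations exist for {\em every} CohFT. Give weight
$2k+1$ to the Hirota derivatives along $t_k$, and let $D_x$ be the derivative
along $\one$. Call a monomial of weight $2m$ {\em normal} if it is divisible by
$D_x^m$. Then each monomial of even weight acts on $\A\cdot\A$ in the same way
as a unique series of normal monomials with constant coefficients (Theorem~1).
Thus there is one Hirota equation for each non-normal monomial of even weight,
and these form a basis of all such equations.

Section 2 sets up the formalism, and Section 3 illustrates it with KdV. In
Section 4 we state Theorem 1 and reduce it to two propositions. The first is
proved in Sections 5 and 6, using the $4$-spin relations of Pandharipande,
Pixton and Zvonkine \cite{PPZ2}. (For the use of tautological relations as
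universal equations see, for instance, \cite{FSZ}.) The second is proved in
Section 7. In Section 8 we pass to the descendent potentials of arbitrary
isolated singularities and of arbitrary smooth projective varieties
(Theorem~2). In Section 9 we show that the equations are equivalent to the
Dubrovin--Zhang hierarchy (Theorem~3). In Section 10 we identify them with
$n$KdV in the case $A_{n-1}$, and extend Givental's construction of solutions
(Theorem~4).

The coefficients of our equations are given by a triangular recursion; we do
not obtain a closed formula in terms of vertex operators. The equations are
polynomial for simple singularities. In general they have infinite order, as
the Toda equation already does, and hold as identities of formal series.

\section{The Hirota formalism.}

Fix a basis $\phi_1=\one,\phi_2,\dots,\phi_N$ of $H$ and write
$t_k=\sum t_k^\alpha\phi_\alpha$ and $x=t_0^1$. An index $a=(\alpha,k)$ has
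{\em weight} $|a|=2k+1$. For a monomial $\bt^\rho$, let $|\rho|$ be its weight,
$\ell(\rho)$ the number of its factors, and $k(\rho)$ the sum of their indices
$k$, so that $|\rho|=2k(\rho)+\ell(\rho)$. We use the same notation for two
more copies $\by=(y_a)$ and $D=(D_a)$ of the variables.

A series in $\h^{\pm1/2},\bt,\by$ is {\em tame} if all its monomials
$\h^p\bt^\rho\by^\sigma$ satisfy
\begin{equation}\label{tame}
|\rho|+|\sigma|\le 3\,(2p+\ell(\rho)).
\end{equation}
There are finitely many such monomials for each value of $2p+\ell(\rho)$, so
tame series form a ring. A {\em tame function} is an expression
$\Phi=\exp\sum_{g\ge0}\h^{g-1}\F^{(g)}(\bt)$ whose exponent is tame; this
notion is taken from \cite{Gi}. The potential (\ref{pot}) is tame because
$\dim\M_{g,n}=3g-3+n$. Its terms with equality in (\ref{tame}) are exactly
those of the topological part of $\Omega$.

For a tame function $\Phi$ put
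\[
K_\Phi=\frac{\Phi(\bt+\sqrt\h\,\by)\,\Phi(\bt-\sqrt\h\,\by)}{\Phi(\bt)^2}
=\sum_{p\ge0}\sum_\rho \h^p\,\bt^\rho K_{p,\rho}(\by).
\]
Only integer $p\geq 0$ occur; for example,
\begin{equation}\label{lnK}
\ln K_\A=2\sum_{g,n\ge0,\ r\ge1}\frac{\h^{g-1+r}}{n!\,(2r)!}\,
\lan\bt^{\otimes n},\by^{\otimes 2r}\ran_{g,n+2r}.
\end{equation}
The series $K_\Phi$ is tame. Hence each $K_{p,\rho}$ is a {\em polynomial},
all of whose terms have even weight. Let $\B(\Phi)\subset\CC[\by]$ be the
linear span of these polynomials.

The pairing $\lan P,b\ran=P(\p_\by)b|_{\by=0}$ identifies the space $\CC[[D]]$
of all formal series with the dual of $\CC[\by]$. The {\em Hirota equation}
defined by $P\in\CC[[D]]$ is
\[
P(D)\,\Phi\cdot\Phi:=
P(\p_\by)\,\Phi(\bt+\sqrt\h\,\by)\,\Phi(\bt-\sqrt\h\,\by)\big|_{\by=0}=0.
\]
It means that $P$ annihilates $\B(\Phi)$. Note that $P$ depends neither on
$\bt$ nor on $\h$. Terms of odd weight act by zero, so we consider only
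{\em even} series $P$, that is, those without such terms.

We also need Givental's group action \cite{GiQ}. Let $R(z)=1+R_1z+\dots$ be a
series of operators on $H$ with $R^t(-z)R(z)=1$. It transforms a CohFT
$\Omega$ into a CohFT $R.\Omega$, defined by a sum over stable graphs
\cite[Section 2]{PPZ1}. The potential of $R.\Omega$ is $\hat R\A$, where
\begin{equation}\label{Rhat}
(\hat R\Phi)(\bt)=\big(e^{\h V/2}\Phi\big)(R^{-1}\bt+T),\qquad
T=z(\one-R^{-1}\one).
\end{equation}
Here $V=\sum(\p_{t_k},V_{kl}\p_{t_l})$, and
$\sum V_{kl}w^kz^l=(1-R^{-1}(w)R^{-1}(z)^t)/(w+z)$.
The operator $\h V$ increases the gap between the two sides of (\ref{tame}).
So does each non-identity term of the substitution, since $T=O(z^2)$. Therefore
both operations in (\ref{Rhat}) are invertible on tame series, and each
coefficient of the result is a finite sum. They and their inverses preserve
the class of tame functions, cf.\ \cite[Proposition 5]{Gi}.

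\section{Example: the KdV hierarchy.}

Take $H=\CC$ and $\Omega_{g,n}=1$. Then every $K_{p,\rho}$ is homogeneous with
respect to the weight. Infinitely many of these polynomials have weight $4$ and
so lie in the plane spanned by $y_0^4$ and $y_0y_1$. The coefficients at $t_0^2$
and at $\h t_2$ are
\[
\tfrac12y_0^4+y_0y_1\qquad\text{and}\qquad \tfrac1{12}y_0^4+\tfrac16y_0y_1 .
\]
They are proportional. The KdV equation
$(D_0D_1-\frac1{12}D_0^4)\,\A\cdot\A=0$ says that all the other coefficients
of weight $4$ are proportional to them too. Thus one coefficient of $K_\A$
dictates the only possible equation, and the problem is to prove that all the
others obey it. This is not a formal matter: for $\exp(\F^{(0)}/\h)$ the second
polynomial becomes $y_0^4/12$, and there is no equation of weight $4$.

\section{The normal form.}

The {\em normal monomials} are $D_x^{|\sigma|}D^\sigma$ with arbitrary
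$\sigma$, i.e.\ the monomials of weight $2m$ divisible by $D_x^m$, $m\ge0$. A
{\em normal series} is a possibly infinite linear combination of them.

\medskip

{\bf Theorem 1.} {\em Let $\A$ be the potential of an arbitrary CohFT with
unit. For each even series $P\in\CC[[D]]$ there is a unique normal series
$P^\sharp$ such that
\begin{equation}\label{main}
(P-P^\sharp)(D)\ \A\cdot\A=0 .
\end{equation}
If $P$ has no terms of weight less than $2m$, then neither has $P^\sharp$.}

\medskip

We call (\ref{main}) the {\em Hirota system} of $\A$. It contains all even
Hirota equations satisfied by $\A$, since for such an equation $P$ uniqueness
gives $P^\sharp=0$.

Put $b_\rho=K_{k(\rho),\rho}\in\B(\A)$. By (\ref{tame}), the terms of $b_\rho$
have weight at most $2|\rho|$, and those of weight $2|\rho|$ depend only on the
topological part of $\Omega$.

\medskip

{\bf Proposition 1.} {\em The polynomials $b_\rho$ span $\B(\A)$.}

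\medskip

{\bf Proposition 2.} {\em For each $m$ the square matrix
$G_m=\big(\lan D_x^mD^\sigma,b_\rho\ran\big)_{|\rho|=|\sigma|=m}$ is
invertible.}

\medskip

{\em Proof of Theorem 1.} By Proposition 1, equation (\ref{main}) is
equivalent to
\begin{equation}\label{rec}
\lan P^\sharp,b_\rho\ran=\lan P,b_\rho\ran\qquad\text{for all }\rho .
\end{equation}
The equations with $|\rho|=m$ involve only terms of weight $\le 2m$, and the
terms of $P^\sharp$ of weight $2m$ enter through the matrix $G_m$. By
Proposition 2 the system is solved uniquely by recursion on $m$. The last
assertion follows from the same recursion. $\square$

\medskip

{\em Remark.} A prototype of Proposition 1 is \cite[Theorem 6]{PPZ2}, which
bounds the dimension of the tautological ring of $\mathcal M_g$ in degree $d$
by the number of partitions of $d$ into at most $g-1-d$ parts. We use the same
relations, and borrow from there the device of auxiliary marked points with an
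extra factor $\psi$. The number $p$ will play the role of $g-1$.

\section{The $A_3$-singularity.}

An even quartic polynomial has two critical points exchanged by the symmetry
and a third one fixed by it. The first two will produce the two factors in
$\A\cdot\A$.

Let $E$ be the space with basis $e_0,e_1,e_2$, form
$(e_i,e_j)=\delta_{i+j,2}$ and unit $e_0$. Define another basis
$\pi_+,\pi_-,\pi_0$ by
\[
e_0=\pi_++\pi_-+\pi_0,\qquad e_1=\sqrt2\,(\pi_+-\pi_-),\qquad
e_2=\pi_++\pi_--\pi_0 .
\]
Let $\omega$ be the topological theory on $E$ whose idempotents are the
$\pi_i$. Thus $\omega_{g,n}(\pi_\pm,\dots,\pi_\pm)=4^{g-1}$ and
$\omega_{g,n}(\pi_0,\dots,\pi_0)=(-2)^{g-1}$, and the mixed terms vanish. For a
parameter $\theta$ put
\[
B_0=\sum_{m\ge0}\frac{(4m-1)!!}{m!}\Big(-\frac{\theta z}2\Big)^m,\qquad
B_2=\sum_{m\ge0}\frac{1+4m}{1-4m}\,\frac{(4m-1)!!}{m!}
\Big(-\frac{\theta z}2\Big)^m .
\]
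Define $R$ through the even and odd parts of these series:
\[
R^{-1}e_1=e_1,\qquad
R^{-1}e_i=B_i^{\rm even}\,e_i+B_i^{\rm odd}\,e_{2-i}\quad(i=0,2).
\]
The component of $R.\omega$ of complex degree $d$ is proportional to
$\theta^d$. For $\theta=1/32$ these are the data of \cite{PPZ2} with $r=4$ and
$\phi=1$, and $R.\omega$ is a shift of Witten's $4$-spin class. The result we
need from there is the following.

\medskip

{\bf The $4$-spin relations} \cite[Theorem 4]{PPZ2}{\bf.} {\em The component of
the class $(R.\omega)_{g,n}(e_{i_1},\dots,e_{i_n})$ of complex degree $d$
vanishes if $4d>2(g-1)+i_1+\dots+i_n$.}

\medskip

Let $E^+$ be the span of $e_0$ and $e_2$, or equivalently of $\pi_++\pi_-$ and
$\pi_0$. For $v\in E^+[z]$ let $f(v)$ be the coefficient at $\pi_++\pi_-$ in
$R^{-1}v$. Thus $f(z^je_i)=z^jB_i$. Introduce the linear map $L$ of power
series and the odd series $\eta=\zeta+\dots$ by
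\[
L(z^k)=\frac{\zeta^{2k+1}}{(2k+1)!!},\qquad \zeta^2=\eta^2+\theta\eta^4 .
\]
Define the {\em order} of $\theta^lz^je_0$ to be $2l$, and that of
$\theta^lz^je_2$ to be $2l+1$.

\medskip

{\bf Lemma 1.} {\em For each $k\ge0$ there is $v_k\in E^+[z,\theta^{-1}]$ such
that $Lf(v_k)=\eta^{2k+1}$ and all terms of $v_k$ have order at most $-k$.}

\medskip

{\em Proof.} Lagrange inversion gives
\[
\eta^\nu=\sum_{m\ge0}\frac{\nu}{\nu+4m}\binom{2m+\nu/2}{m}(-\theta)^m
\zeta^{\nu+2m}.
\]
The coefficient of $\eta$ at $\zeta^{2m+1}$ is therefore
$\frac{(4m-1)!!}{m!\,(2m+1)!!}(-\theta/2)^m$, and that of $\theta\eta^3$ is
$6m/(1-4m)$ times this number. Hence $LB_0=\eta$ and
$LB_2=\eta+\frac43\theta\eta^3$. We take $v_0=e_0$ and
$v_1=\frac3{4\theta}(e_2-e_0)$.

The map $L$ turns multiplication by $z$ into integration from $0$ against the
form $\zeta\,d\zeta=(\eta+2\theta\eta^3)\,d\eta$. Thus
$Lf(zv_k)=\frac{\eta^{2k+3}}{2k+3}+\frac{2\theta\,\eta^{2k+5}}{2k+5}$, and we
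can put
\[
v_{k+2}=\frac{2k+5}{2\theta}\Big(zv_k-\frac{v_{k+1}}{2k+3}\Big).
\]
The bound on the order follows by induction. $\square$

\section{From $A_3$ to $\A\cdot\A$.}

Here we prove Proposition 1. Let $\Lambda$ be a linear functional on
$\CC[\by]$ which vanishes on all $b_\rho$, and write
$\Lambda K_\A=\sum\h^p\lambda_p(\bt)$. We have to show that all $\lambda_p$
vanish. Suppose not, and fix the smallest $p$ with $\lambda_p\ne0$.

\medskip

{\bf 1.} The dilaton equation, applied to (\ref{lnK}), gives
\[
\p K_\A/\p t_1^1=\Big(2\h\,\p_\h+\sum t_a\p_{t_a}\Big)K_\A .
\]
If $k(\rho)<p$, then $2p+\ell(\rho)>0$. So $K_{p,\rho}$ is a multiple of
$K_{p,\rho'}$, where $\bt^{\rho'}=t_1^1\bt^\rho$. Repeating this we find that
$K_{p,\rho}$ is a multiple of one of the polynomials $b$. Therefore
\begin{equation}\label{heavy}
\text{every monomial $\bt^\rho$ of $\lambda_p$ has $k(\rho)>p$.}
\end{equation}

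\medskip

{\bf 2.} Let $\tilde\A$ be the potential of the CohFT
$\Omega\otimes(R.\omega)$ on $H\otimes E$, with $R$ and $\omega$ from
Section 5. By the projection formula and the axioms for $\Omega$, this theory
equals $(1\otimes R).(\Omega\otimes\omega)$. The potential of
$\Omega\otimes\omega$ at the point $\sum\bt^i\otimes\pi_i$ is
\[
\A(4\h;\bt^+)\ \A(4\h;\bt^-)\ \A(-2\h;\bt^0),
\]
where the first argument replaces $\h$. For $\bv\in H\otimes E^+[z]$ put
\[
\tilde K(\bv,\by)=\tilde\A(\bv+\sqrt{2\h}\,\by\otimes e_1)\big/\tilde\A(\bv).
\]
The operator $R$ fixes $e_1$ and preserves its orthogonal complement $E^+$. So
in formula (\ref{Rhat}) the vector $T$ lies in $H\otimes E^+[[z]]$, and $V$
differentiates only along $H\otimes E^+[z]$. Write points of this space as
$\bw=\bt\otimes(\pi_++\pi_-)+\bt^0\otimes\pi_0$. Adding
$\sqrt{2\h}\,\by\otimes e_1$ gives $\bt^\pm=\bt\pm\sqrt{4\h}\,\by$. We obtain
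\begin{equation}\label{tildeK}
\tilde K=\frac{e^{\h V/2}\big(K_\A(4\h;\bt,\by)\,\G\big)}{e^{\h V/2}\,\G}
\bigg|_{\bw=R^{-1}\bv+T},\qquad \G=\A(4\h;\bt)^2\A(-2\h;\bt^0).
\end{equation}
The operations applied here to $K_\A$ are linear and do not involve $\by$.
Hence they commute with $\Lambda$.

Consider a term of $\ln\tilde K$ of genus $g$ with $2r$ insertions of $e_1$ and
$n_2$ insertions of $e_2$. It carries the factor $\h^{q}$, where $q=g-1+r$. By
the $4$-spin relations its degree in $\theta$ is at most $(q+n_2)/2$. This
bound is additive, so it holds for $\tilde K$ and for $\Lambda\tilde K$. Now
substitute
\begin{equation}\label{subst}
\bv=-\sum_{j\ge1}s_j\,\one\otimes zv_j+\varepsilon\sum_{k\ge0}\gamma_k\otimes v_k .
\end{equation}
Here $\varepsilon$ and $s_j$ are scalar variables, and $\gamma_k$ are
$H$-valued variables. Put $\deg s_j=j$ and $\deg\gamma_k=k$. The bound on the
order in Lemma 1 gives the following property of the coefficient of
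$\Lambda\tilde K$ at $\h^p$:
\begin{equation}\label{bound}
\text{if a term contains $\theta^l$ and has degree $e$ in $(s,\gamma)$, then
$2l+e\le p$.}
\end{equation}

\medskip

{\bf 3.} Let us compute this coefficient. Write
$\ln\G=\sum\h^{g-1}\G^{(g)}$. By Wick's formula, (\ref{tildeK}) expresses
$\Lambda\tilde K$ as a sum over connected graphs with a root. The root carries
a derivative of some $(4\h)^q\lambda_q$, the other vertices carry derivatives of
the $\h^{g-1}\G^{(g)}$, and the edges carry $\h V$. The power of $\h$ is $q$
plus the number of loops plus the sum of the genera of the other vertices. By
minimality of $p$, only trees with $q=p$ and with all genera zero contribute to
$\h^p$. By Taylor's formula their sum is $4^p\lambda_p(\bar\bt)$, where
$\bar\bt-\bt$ is the sum over all branches which can be attached to the root.

Each branch has an end vertex, carrying a first derivative of $\G^{(0)}$. By
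tameness, each monomial of $\G^{(0)}$ has at least three factors with index
$k=0$. Hence $\bar\bt-\bt$ is at least quadratic in the constant term of
$\bw(z)$. Under the substitution (\ref{subst}) that constant term is divisible
by $\varepsilon$. Therefore
\begin{equation}\label{tbar}
\begin{gathered}
\bar\bt=h\,\one+\varepsilon\,\ba+O(\varepsilon^2),\\
h=z\Big(1-f(v_0)-\sum s_jf(v_j)\Big),\qquad \ba=\sum\gamma_kf(v_k).
\end{gathered}
\end{equation}
By Lemma 1 we have $f(v_0)=1+O(z)$ and $f(v_j)=O(z^j)$, so $h=O(z^2)$.

Regard for a moment the coefficients of $h=\sum_{j\ge1}h_jz^{j+1}$ and of
$\ba=\sum_{k\geq 0} a_kz^k$ as independent variables, with $\deg h_j=j$ and
$\deg a_k=k$. Since $\lambda_p\ne0$, we can write
\[
\lambda_p(h\,\one+\varepsilon\,\ba)=\varepsilon^n\mu(h,\ba)+O(\varepsilon^{n+1}),
\qquad \mu\ne0 .
\]
By tameness $\mu$ is a polynomial. The coefficient of $\Lambda\tilde K$ at
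$\h^p\varepsilon^n$ is then $4^p\mu(h,\ba)$, with $h$ and $\ba$ given by
(\ref{tbar}). By (\ref{heavy}),
\begin{equation}\label{heavy2}
\text{a monomial of $\mu$ of degree $d$ with $l$ factors $h_j$ has $d+l>p$.}
\end{equation}

\medskip

{\bf 4.} We show that (\ref{bound}) and (\ref{heavy2}) are incompatible. Put
$Y=L(1-h/z)=\zeta+\dots$, and introduce new variables $c_j,\beta_k$ by
\[
\zeta^2=Y^2\Big(1+\sum_{j\ge1}c_jY^{2j}\Big),\qquad
L\ba=\sum_{k\ge0}\beta_kY^{2k+1}.
\]
This is an invertible triangular polynomial change of variables. It is
homogeneous for $\deg c_j=j$, $\deg\beta_k=k$, and each $h_j$ is a polynomial
in $c$ without constant term. So (\ref{heavy2}) remains true for $\mu$ written
in the variables $(c,\beta)$, with $l$ counting the factors $c_j$.

Under the substitution (\ref{tbar}), Lemma 1 gives
\[
Y=\eta+\sum_{j\ge1}s_j\eta^{2j+1},\qquad
\sum\beta_kY^{2k+1}=\sum\gamma_k\eta^{2k+1}.
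\]
Invert the first series and write
\[
\eta^2=Y^2\Big(1+\sum_{j\ge1}r_jY^{2j}\Big),\qquad
\eta^4=Y^4\Big(1+\sum_{j\ge1}r'_jY^{2j}\Big).
\]
Then $r_j$, $r'_j$, $\beta_k$ are homogeneous polynomials in $(s,\gamma)$, of
degrees $j$, $j$, $k$, which do not contain $\theta$. We have
$r'_j=-4s_j+\dots$ and $\beta_k=\gamma_k+\dots$, so
$(s,\gamma)\mapsto(r',\beta)$ is an invertible triangular change of variables.
The relation $\zeta^2=\eta^2+\theta\eta^4$ now reads
\[
c_1=r_1+\theta,\qquad c_j=r_j+\theta\,r'_{j-1}\quad(j\ge2).
\]

Let $l$ be the largest number of factors $c_j$ in a monomial of $\mu$, and let
$\mu_l(c;\beta)$ be the sum of the terms with $l$ such factors. The coefficient
of $\mu$ at $\theta^l$ is $\mu_l(1,r'_1,r'_2,\dots;\beta)$. It is non-zero,
because a non-zero form of degree $l$ in $c$ remains non-zero when we put
$c_1=1$. A monomial of $\mu_l$ of degree $d$ contributes terms of degree
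$e=d-l$ in $(s,\gamma)$, and $2l+e=d+l>p$ by (\ref{heavy2}). This contradicts
(\ref{bound}) and proves Proposition 1. $\square$

\section{The matrices $G_m$.}

Here we prove Proposition 2. Since $G_m$ depends only on the topological part
of the theory, we may assume that $\Omega$ is topological. Then (\ref{tame}) is
an equality for all terms of $K_\A$. In particular we may put $\h=1$, and
$b_\rho$ is homogeneous of weight $2|\rho|$.

Let $I$ be the set of monomials of weight $\le m$, and let
$w=\sum_{\sigma\in I}|\sigma|$. Let $M(s)$ be the matrix of the coefficients of
$K_\A(\bt,\by+s\one)$ at $\bt^\nu\by^\sigma$, where $\nu,\sigma\in I$. We
compute the coefficient of $\det M(s)$ at $s^w$ in two ways.

\medskip

{\bf 1.} The series $\ln K_\A(\bt,\by+s\one)$ vanishes at $\bt=\by=0$, by the
string equation. Discard its terms independent of $\bt$ and its terms
independent of $\by$. This multiplies $M(s)$ by unitriangular matrices and does
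not change the determinant.

The remaining terms come from correlators with $n\ge2$ insertions
$a_iz^{k_i}$ and $j$ insertions $s\one$. If $(g,n)\ne(0,2)$, the string
equation shows that such a correlator vanishes unless $j\le\sum k_i$. If
$(g,n)=(0,2)$, it vanishes unless $j=k_1+k_2+1$, and then it equals
$s^j\binom{k_1+k_2}{k_1}(a_1,a_2)$. Consequently every remaining term
$s^j\bt^\nu\by^\sigma$ has $2j\le|\nu|+|\sigma|$, and the terms with equality
add up to
\[
\int_{-s}^s\Big(\sum_k t_k\frac{\xi^k}{k!},\ \sum_l y_l\frac{\xi^l}{l!}\Big)d\xi .
\]
So the coefficient of $\det M(s)$ at $s^w$ is the determinant of the
$I\times I$ matrix of coefficients of the exponential of this integral, taken
at $s=1$.

Expand $\sum t_k\xi^k/k!$ in Legendre polynomials. The $k$-th coefficient
$\bar t_k$ is a non-zero multiple of $t_k$ plus a combination of the $t_{k'}$
with $k'>k$. Hence $t_k\mapsto\bar t_k$ is an automorphism of the quotient of
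$\CC[\bt]$ by the ideal of terms of weight $>m$. Do the same for $\by$. The
exponential becomes $\exp\sum_k\frac2{2k+1}(\bar t_k,\bar y_k)$. Its matrix is
block diagonal with respect to the weight, and the blocks are non-degenerate
because the form on $H$ is. Thus {\em the coefficient of $\det M(s)$ at $s^w$
is non-zero.}

\medskip

{\bf 2.} By Proposition 1 and homogeneity,
$K_\A=\sum_{\nu,\rho}A_{\nu\rho}\bt^\nu b_\rho(\by)$ for some constants
$A_{\nu\rho}$. Let $C_{\rho\sigma}$ be the coefficient of $b_\rho(\by+\one)$ at
$\by^\sigma$. Then
\[
M_{\nu\sigma}(s)=\sum_\rho A_{\nu\rho}\,s^{2|\rho|-|\sigma|}\,C_{\rho\sigma}.
\]
By the Cauchy--Binet formula, $\det M(s)$ is a sum over sets $I'$ of monomials
of the same cardinality as $I$. The term of $I'$ is proportional to
$s^{2w'-w}$, where $w'=\sum_{\rho\in I'}|\rho|$. We have $w'>w$ unless $I'=I$.
So the term of $I$ is non-zero, and the matrix
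$(C_{\rho\sigma})_{\rho,\sigma\in I}$ is invertible.

Suppose now that $b=\sum_{|\rho|=m}\kappa_\rho b_\rho$ is annihilated by all
normal monomials of weight $2m$. Then $b$ has degree less than $m$ in $y_0^1$.
Since $b$ has weight $2m$, all terms of $b(\by+\one)$ have weight greater than
$m$. This means that $\sum\kappa_\rho C_{\rho\sigma}=0$ for all $\sigma\in I$,
so all $\kappa_\rho$ vanish. Proposition 2 follows, and the proof of Theorem 1
is complete. $\square$

\section{From ancestors to descendents.}

Let $f$ be an isolated hypersurface singularity with a primitive form. At a
semisimple point $\tau$ of the base of its miniversal deformation, Givental's
total ancestor potential $\A_\tau$ is, up to a factor independent of $\bt$, the
potential of the CohFT $R_\tau.\omega_\tau$. Here $\omega_\tau$ is the
topological theory of the Frobenius algebra at $\tau$, and $R_\tau$ comes from
stationary phase asymptotics \cite{GiQ,Gi}. By a theorem of Milanov
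\cite[Theorem 1.1]{M1}, the coefficients of $\A_\tau$ extend holomorphically to
all $\tau$. With the calibration equal to $1$ at $\tau=0$, as in \cite{Gi}, the
total descendent potential is $\D_f=\A_0$.

For a smooth projective variety $X$, let $\D_X$ be the total descendent
potential of its Gromov--Witten theory. It is defined over the Novikov ring
$\CC[[Q]]$ of effective curve classes modulo torsion.

\medskip

{\bf Theorem 2.} {\em (a) Theorem 1 holds for the potentials $\A_\tau$ of every
isolated hypersurface singularity $f$, at all points $\tau$. In particular it
holds for $\D_f$.

(b) Let $X$ be any smooth projective variety. For each even series $P$ with
coefficients in $\CC[[Q]]$ there is a unique normal series $P^\sharp$ with
coefficients in $\CC[[Q]]$ such that $(P-P^\sharp)(D)\,\D_X\cdot\D_X=0$.}

\medskip

{\em Proof.} (a) Semisimple points are dense. By continuity $\A_\tau$ is tame
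for all $\tau$, and its matrices $G_m$ are those of $\omega_\tau$. They are
invertible by Proposition 2. So (\ref{rec}) has a unique solution $P^\sharp$
for each $\tau$, and its coefficients are holomorphic in $\tau$. The finite
sums $\lan P-P^\sharp,K_{p,\rho}\ran$ vanish at semisimple points by Theorem 1,
hence everywhere.

(b) Let $\A$ be the potential of the Gromov--Witten CohFT of $X$, i.e.\ the
ancestor potential at $\tau=0$. By Proposition 1 each $K_{p,\rho}$ is a
combination of the polynomials $b$ over the fraction field of $\CC[[Q]]$. The
matrices $G_m$ are invertible over $\CC[[Q]]$, by Proposition 2 applied at
$Q=0$. Pairing with normal monomials therefore shows that the coefficients of
the combination lie in $\CC[[Q]]$.

According to \cite{KM2} and \cite[Section 5]{GiQ}, up to a constant factor,
\[
\D_X(\bt)=e^{W(\bt-z\one,\,\bt-z\one)/2\h}\,\A([S\bt]_+).
\]
Here $[\ ]_+$ discards negative powers of $z$, and the operator
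$S=1+S_1z^{-1}+\dots$ and the quadratic form $W$ are built from two-point
invariants of genus $0$. At $\tau=0$ we have $S=1$ and $W=0$ modulo $Q$, and
their coefficients at each $Q^d$ have finitely many terms for dimensional
reasons. It follows that
\[
K_{\D_X}(\bt,\by)=(UK_\A)([S\bt]_+,\by),\qquad
(Ub)(\by)=e^{W(\by,\by)}\,b([S\by]_+),
\]
where $U$ is an automorphism of $\CC[\by][[Q]]$ equal to the identity modulo
$Q$. So Hirota equations for $\D_X$ make sense $Q$-adically, and $P$ is such an
equation if and only if $\lan P,Ub_\rho\ran=0$ for all $\rho$. The map from
normal series to sequences given by $P\mapsto(\lan P,Ub_\rho\ran)_\rho$ is
bijective modulo $Q$, by Proposition 2. Hence it is bijective. $\square$

\medskip

{\em Example.} Let $X=\CC P^1$, and let $D_{\rm pt}$ be the derivative along
the class of a point. The Toda equation \cite{OP} says that
$(D_{\rm pt}^2)^\sharp=2Q\cosh D_x$.

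\section{From Hirota equations to flows.}

Let $\A$ be the potential of a CohFT, or one of the potentials in
Theorem 2(a). For a tame function $\Phi$ put
\[
u_\alpha=\h\,\p_x\p_{t_0^\alpha}\ln\Phi,\qquad
u_\alpha^{(j)}=(\sqrt\h\,\p_x)^ju_\alpha .
\]

{\bf Theorem 3.} {\em There are unique power series $\Pi_{ab}$ in the variables
$u_\alpha^{(j)}$ such that $\Phi=\A$ satisfies
\begin{equation}\label{DZ}
\h\,\p_{t_a}\p_{t_b}\ln\Phi=\Pi_{ab}(u,u^{(1)},u^{(2)},\dots)\qquad
\text{for all }a,b .
\end{equation}
A tame function $\Phi$ satisfies the Hirota system of $\A$ if and only if it
satisfies (\ref{DZ}). The flows
$\p u_\alpha/\p t_a=\p_x\Pi_{a,(\alpha,0)}$ commute. For any series
$U_\alpha\in\CC[[x,\h]]$ without constant terms there is a tame solution with
$u_\alpha=U_\alpha$ on the $x$-axis, and it is unique up to the exponential of
an affine function of $\bt$.}

\medskip

The equations (\ref{DZ}) are by definition those for tau-functions of the
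Dubrovin--Zhang hierarchy \cite{DZ,BPS}. The existence of the series $\Pi_{ab}$
is the known polynomiality property mentioned in Section 1; the proof below
does not use it.

\medskip

{\em Proof.} Let $\fA$ be the algebra of power series in symbols $w_\sigma$,
$\ell(\sigma)\ge2$, where $w_\sigma$ has weight $|\sigma|$. It is complete with
respect to the weight, and has commuting derivations
$\p_aw_\sigma=w_{a\sigma}$. For a tame $\Phi$ the series
$\h^{\ell(\sigma)/2}\p^\sigma\ln\Phi$ has order at least $|\sigma|/3$ in
$(\bt,\sqrt\h)$. Sending $w_\sigma$ to this series defines therefore a
continuous homomorphism $\ev_\Phi:\fA\to\CC[[\bt,\sqrt\h]]$. Let
$\fA_0\subset\fA$ consist of the series in those symbols which correspond to
the $u_\alpha^{(j)}$. For even $P$ put
\[
[P]=\Big\lan P,\ \exp\Big(2\sum_{\ell(\sigma)\ {\rm even}}
w_\sigma\by^\sigma/\sigma!\Big)\Big\ran\in\fA .
\]
Then $\ev_\Phi[P]=(P(D)\Phi\cdot\Phi)/\Phi^2$, and $[D^\sigma]$ equals
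$2w_\sigma$ plus products of total weight $|\sigma|$. Let $J$ be the closed
differential ideal generated by the elements $[D_aD_b-(D_aD_b)^\sharp]$.

\medskip

{\bf 1.} We claim that $\fA=\fA_0+J$. Consider the ideal in $\CC[D]$ generated
by the parts of weight $|a|+|b|$ of the series $D_aD_b-(D_aD_b)^\sharp$. Modulo
this ideal, each quadratic monomial is a combination of normal monomials of the
same weight. A normal monomial other than $1$ is either $D_xD_{(\alpha,0)}$, or
$D_x$ times a monomial with at least two factors. By induction on the weight,
every monomial with at least two factors is congruent to a combination of the
monomials $D_x^{j+1}D_{(\alpha,0)}$.

The derivations $\p_a$ preserve the span of products. So each $w_\sigma$
belongs to $\fA_0$ modulo $J$, products of the same weight, and terms of higher
weight. The factors in the products have smaller weight. By induction, each
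homogeneous element of $\fA$ is congruent, modulo $J$ and higher weights, to an
element of $\fA_0$ of the same weight. Iteration proves the claim, and shows
that the reduction to $\fA_0$ does not lower weights.

\medskip

{\bf 2.} The map $\ev_\A$ is injective on $\fA_0$. Indeed, at $\h=0$ the string
equation gives
\[
\p_x^ju_\alpha=(\phi_\alpha,\ \delta_{j1}\one+t_j)+O(\bt^2).
\]
Grade $\fA_0$ by the total number of $x$-derivatives. Let $F\in\fA_0$ be
non-zero, and let $F_e$ be its lowest component. It is a polynomial in
$u^{(1)},\dots,u^{(e)}$ whose coefficients are series in $u$. The coefficient
of $\ev_\A F$ at $\h^{e/2}$ is $F_e(u,\p_xu,\dots,\p_x^eu)|_{\h=0}$. It is
non-zero, since up to constants the arguments form a system of formal
coordinates on the space of $t_0,\dots,t_e$.

\medskip

{\bf 3.} By Theorems 1 and 2(a), $J\subset\ker\ev_\A$. Hence
$\fA=\fA_0\oplus J$ and $J=\ker\ev_\A$. In particular $J$ contains all
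$[P-P^\sharp]$, and $\Phi$ satisfies the Hirota system if and only if
$\ev_\Phi J=0$. The series $\Pi_{ab}$ must be the projection of $w_{ab}$ to
$\fA_0$. Its linear terms of weight $|a|+|b|$ correspond to normal monomials.
So step 1 applies equally to the closed differential ideal $J'\subset J$
generated by the $w_{ab}-\Pi_{ab}$, and $J'=J$. This proves the equivalence
with (\ref{DZ}). The flows are given by the derivations $\p_a$ of
$\fA/J=\fA_0$, and therefore commute.

\medskip

{\bf 4.} Given $U_\alpha$, define a homomorphism
$\iota:\fA\to\fA_0\to\CC[[\sqrt\h]]$ by
$u_\alpha^{(j)}\mapsto\h^{j/2}\p_x^jU_\alpha|_{x=0}$. Up to affine terms, the
only possible solution is
\[
\ln\Phi=\sum_{\ell(\sigma)\ge2}\h^{-\ell(\sigma)/2}\,\iota(w_\sigma)\,
\bt^\sigma/\sigma! .
\]
The powers of $\sqrt\h$ in $\iota(w_\sigma)$ have the parity of $\ell(\sigma)$,
since the generators of $J$ contain only even weights. They are at least
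$\ell(\sigma)-2$, since each $\p_a$ raises the number of $x$-derivatives in
$\fA_0$. They are at least $|\sigma|/3$, since $u_\alpha^{(j)}$ has weight $j+2$
and its image has order at least $(j+2)/3$. Thus $\Phi$ is a tame function. The
Taylor coefficients of $\ev_\Phi F$ are multiples of the $\iota(\p^\rho F)$,
and so vanish for $F\in J$. $\square$

\section{Some applications.}

Let $f$ be a weighted-homogeneous singularity of conformal dimension $d$, and
let $\phi_\alpha$ be a homogeneous basis with degrees $q_\alpha$. Correlators of
$\D_f$ vanish unless $\sum(k_i+q_{\alpha_i}-1)=(3-d)(g-1)$. By (\ref{lnK}),
each $K_{p,\rho}$ is then homogeneous for the grading
\[
\deg y_{(\alpha,k)}=\deg D_{(\alpha,k)}=k+q_\alpha+(1-d)/2 .
\]
By uniqueness, the map $P\mapsto P^\sharp$ preserves this grading. For simple
singularities $d<1$ and all the degrees are positive. So the normal form of a
monomial is a polynomial.

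\medskip

{\bf Corollary.} {\em For the $A_{n-1}$-singularity, the tame solutions of the
Hirota system of $\D_f$ are exactly the tame tau-functions of the $n$KdV
hierarchy, with the times rescaled as in \cite{Gi}.}

\medskip

{\em Proof.} Tau-functions of $n$KdV are characterized by equations of the form
(\ref{DZ}) with universal differential polynomials on the right, see \cite{Di}.
By \cite[Theorems 1 and 5]{Gi} these equations hold for $\D_f$. By the
uniqueness in Theorem 3 the polynomials are our $\Pi_{ab}$. $\square$

\medskip

Thus for $A_{n-1}$ Theorem 2(a) takes the form of Givental's theorem, on which
this identification relies. In that case the normal monomials are freely
generated by the $D_x^{2k+1}D_{(i,k)}$, where $0<i<n$ and $k\ge0$, of degrees
$((n+2)k+i+1)/n$. So they are counted by partitions into parts not congruent to
$0,\pm1$ modulo $n+2$. Compare the enumeration of Hirota equations by
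characters of affine Lie algebras in \cite{DJKM}.

Finally, let $\Omega$ be a CohFT whose Frobenius algebra is semisimple. By
Teleman's theorem \cite{Te}, $\Omega=R.\omega$ for some $R$, where $\omega$ is
the topological part of $\Omega$. Let $\bt^1,\dots,\bt^N$ be the components of
$\bt$ in an orthonormal basis consisting of multiples of the idempotents. The
next statement extends the construction of \cite[Theorem 4]{Gi}, in its
ancestor form, and adds the converse.

\medskip

{\bf Theorem 4.} {\em The tame solutions of the Hirota system of $R.\omega$ are
exactly the functions $\hat R\prod_{i=1}^N\Phi_i(\bt^i)$, where the $\Phi_i$
are tame tau-functions of the KdV hierarchy.}

\medskip

{\em Proof.} A tame $\Phi$ solves the Hirota system of $\A$ if and only if
$\B(\Phi)\subset\B(\A)$. The sum of two copies of $\h V/2$, acting in the
variables $\bt\pm\sqrt\h\,\by$, equals $\h V_\bt/4+V_\by/4$. Therefore
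\[
(\hat R\Phi)^2K_{\hat R\Phi}=
\big(e^{\h V_\bt/4}e^{V_\by/4}(\Phi^2K_\Phi)\big)(R^{-1}\bt+T,\ R^{-1}\by).
\]
The operations in $\bt$ are invertible. So $\B(\hat R\Phi)$ is the image of
$\B(\Phi)$ under the automorphism $b\mapsto(e^{V/4}b)(R^{-1}\by)$ of
$\CC[\by]$, and we may assume that $R=1$.

Let $\A_{\rm pt}$ be the potential of Section 3. The potential of $\omega$ is
$\A=\prod_i\A_{\rm pt}(\Delta_i\h;\sqrt{\Delta_i}\,\bt^i)$ for some non-zero
constants $\Delta_i$. Hence $\B(\A)\subset\B(\A_{\rm pt})^{\otimes N}$. This is
an equality, because by Propositions 1 and 2 both sides have the same dimension
in each weight. By the Corollary with $n=2$, products of KdV tau-functions are
therefore solutions. Conversely, the system contains the equations $D_aD_b$
with $a$ and $b$ in different groups of variables, so each solution is a
product $\prod\Phi_i(\bt^i)$. It also contains the Hirota system of
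$\A_{\rm pt}$ in each group, so each $\Phi_i$ is a KdV tau-function. $\square$

\medskip

{\em Remark.} The proof expresses the Hirota system of a singularity at a
semisimple point $\tau$ through the KdV equations and the series $R_\tau$. The
normal forms are holomorphic in $\tau$, so the equations for $\D_f$ are their
limits as $\tau\to0$. Thus they can be computed from the Frobenius structure
alone.

\end{document}
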